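\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,bm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\ep{\textsf{E}}
\def\pr{\textsf{P}}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cG{\mathcal G}
\def\cD{\mathcal D}
\def\Bin{\mathrm{Bin}}

\begin{document}

\begin{center}
{\LARGE\bf The Gaussian approximation for arbitrary\\[4pt] response-adaptive designs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Gaussian approximations for urn models and other adaptive designs are usually obtained for one design at a time, through a coupling that depends on the unknown parameter. We prove an approximation that holds for all designs at once and does not use the parameter. After a burn-in of $m$ observations, responses from a regular parametric model can be converted, one for one and as they arrive, into a sequence whose whole infinite law is close in total variation to that of an i.i.d.\ Gaussian sequence. The reverse conversion is also possible. Hence every adaptive trial with $d$ treatments is reproduced, with all its assignments and decisions, by a trial with Gaussian responses, and conversely. For binary, categorical, normal and one-parameter exponential family responses the error is $O(\sqrt{d/m})$, whatever the design and however long the trial. This order is exact for every non-Gaussian one-parameter exponential family. As applications, we obtain a Brownian representation of the generalized Friedman's urn with arbitrary addition rules, a bound on the power of all two-treatment designs, and the equality of the binary and Gaussian minimax regrets up to $O(n^{1/3}\sqrt{\log n})$.
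\end{abstract}

\section{Introduction.}

A response-adaptive design lets the outcomes already seen in a clinical trial influence the treatment of the next patient. The randomized play-the-winner rule (Wei and Durham, 1978) and the generalized Friedman's urn (Wei, 1979) are classical examples. Others are biased coins (Hu and Zhang, 2004) and posterior sampling (Thompson, 1933). The exact law of such a trial is rarely tractable, so the analysis and the comparison of designs rest on Gaussian approximations; see Hu and Rosenberger (2006).

The setting is as follows. There are $d$ treatments. Patient $n$ receives the assignment $\bm X_n$, which is the $k$th unit vector if treatment $k$ is given. The response then has law $P_{\theta_k}$, independently of the past, where $\theta_k$ is an unknown point of a compact set $\Theta\subset\mathbb R^p$. We call $\cP=\{P_\theta:\theta\in\Theta\}$ the {\bf response model}. The allocation numbers are $\bm N_n=\bm X_1+\dots+\bm X_n$. In an urn design, $\bm X_n$ is drawn with probabilities proportional to the urn composition $\bm Y_{n-1}$, and
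\begin{equation}\label{urn}
\bm Y_n=\bm Y_{n-1}+\bm X_n\bm D_n ,
\end{equation}
where the added row $\bm X_n\bm D_n$ is a function of the responses and assignments observed so far.

The asymptotic normality of $(\bm Y_n,\bm N_n)$ is due to Janson (2004) and Bai and Hu (2005). Bai, Hu and Zhang (2002) approximated the two-color urn almost surely by a Gaussian process. Zhang and Hu (2009) did this for $(\bm Y_n,\bm N_n)$ with any number of colors, when the conditional means of the $\bm D_n$ converge to a matrix whose second eigenvalue is at most half the first. Later work covers unbalanced urns and other stable designs (Zhang, 2016, 2026), and there are now couplings for quite general martingales (Cattaneo, Masini and Underwood, 2022; Fang, Koike and Su, 2026).

One purpose of these approximations is statistical inference, and here they leave a gap. The coupling is built from the true parameter, and it is not required to respect the order in which data arrive. It describes a given design, but it does not show that a good design for Gaussian responses has a counterpart for binary ones. Nor does it show that what is impossible for Gaussian responses is impossible for binary ones. For such conclusions one needs a comparison of experiments in the sense of Le Cam (1986), by a transformation that is both parameter-free and non-anticipating.

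Comparisons of this kind were formulated by Greenshtein (1996) and Norberg (2002). Le Cam (1986, Chapter 13) gave a local Gaussian approximation for experiments with a stopping rule. Hirano and Porter (2023) treated batched designs and Adusumilli (2025, 2026) fully adaptive ones; see also Kuang and Wager (2024). These are limit theorems for a trial of length $n$, with parameters within $O(n^{-1/2})$ of a known point. To our knowledge, no approximation was known that is uniform over the parameter set, the design and the length of the trial.

In this paper we prove such an approximation and find its exact order. A burn-in of $m$ patients per treatment is already at distance of order $\sqrt{d/m}$ from its Gaussian counterpart. We show that an arbitrary adaptive continuation, even an infinite one, increases this distance by at most a constant factor. No additional patients are needed.

The proof embeds the score of each response in Brownian motion, which matches the two likelihoods to first order. The embedding times are random, so a stock of unused responses is needed to deliver one output for each input. The stock is built and maintained by diluting the output with a small amount of noise, at a rate inversely proportional to the current stock. Several ingredients are borrowed. Skorokhod's embedding was used for the equivalence of experiments by Grama and Neumann (2006). The passage from local to global approximations by sample splitting follows Le Cam (1986) and Nussbaum (1996). That a sample can be slightly enlarged at little cost is the theme of Mammen (1986) and Axelrod et al.\ (2024), and our lower bound counts errors as the latter paper does. The control of the stock uses a Lyapunov function in the manner of Lamperti (1960).

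Section 2 states the approximation theorems, which are proved in Section 5. Section 3 develops the local approximations on which they rest, and Section 4 gives applications. Vectors are rows and $'$ denotes transposition. Positive constants $c,C$ may change from line to line; unless stated otherwise they depend only on the response models. We write $\|\nu-\nu'\|_{TV}=\sup_A|\nu(A)-\nu'(A)|$ and $h^2(\nu,\nu')=\int(\sqrt{d\nu}-\sqrt{d\nu'})^2$. Recall that $h^2/2\le\|\cdot\|_{TV}\le h$, that $h$ is a metric which Markov kernels do not increase, and that $h^2$ is subadditive over products. All sample spaces are standard Borel. A {\bf rule} is a measurable map which may also use an independent random seed.

\section{Gaussian approximation.}

We put two assumptions on a response model. The first is ordinary regularity.

\begin{assumption}\label{A1}
The laws $P_\theta$ are mutually absolutely continuous. For each $\vartheta\in\Theta$ there is a score vector $\bm s_\vartheta$ with $\ep_\vartheta\bm s_\vartheta=\bm 0$ and $\ep_\vartheta\|\bm s_\vartheta\|^4\le C$, such that
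\begin{equation}\label{smooth}
\ep_\vartheta\Big(\frac{dP_\theta}{dP_\vartheta}-1-(\theta-\vartheta)\bm s_\vartheta'\Big)^2\le C\|\theta-\vartheta\|^4\quad\text{if }\|\theta-\vartheta\|\le c .
\end{equation}
The eigenvalues of the Fisher information $\bm I_{\cP}(\vartheta)=\ep_\vartheta[\bm s_\vartheta'\bm s_\vartheta]$ are at least $c$. There are estimators $\widehat\theta_n\in\Theta$, based on $n$ i.i.d.\ responses, with $\sup_\theta\ep_\theta\|\widehat\theta_n-\theta\|^4\le Cn^{-2}$.
\end{assumption}

The second assumption is needed only for the optimal rate. It says that the score can be revealed in finitely many scalar steps.

\begin{assumption}\label{A2}
There is an integer $J$ such that, for each $\vartheta\in\Theta$,
$$\bm s_\vartheta=f_1\bm v_1+\dots+f_J\bm v_J ,$$
where the $\bm v_j=\bm v_j(\vartheta)$ are nonrandom vectors and the $f_j=f_{j,\vartheta}$ are real functions of the response with
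$$\ep_\vartheta[f_j\,|\,f_1,\dots,f_{j-1}]=0,\qquad \ep_\vartheta f_j^2=1,\qquad \ep_\vartheta e^{c|f_j|}\le C .$$
\end{assumption}

\begin{remark}\label{examples}\rm
Both assumptions hold in the following models. In each case (\ref{smooth}) is Taylor's formula, and the estimators are obtained by fitting sample moments.

(a) Responses in $\{1,\dots,q\}$ with positive probabilities $\bm\pi(\theta)$, where $\bm\pi$ is $C^2$ and $\|\bm\pi(\theta)-\bm\pi(\vartheta)\|\ge c\|\theta-\vartheta\|$ near $\Theta$. Take for $f_j$, $j<q$, the normalized version of $I\{\xi=j\}-I\{\xi\ge j\}P_\vartheta(\xi=j\,|\,\xi\ge j)$. These martingale differences form an orthonormal basis of the functions with mean zero.

(b) One-parameter exponential families, with $\Theta$ a compact interval in the interior of the natural parameter space. Here $J=1$.

(c) Normal responses with unknown mean and variance. If $z$ is the standardized response, take $f_1=(z^2-1)/\sqrt2$ and $f_2=z$.

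(d) Gaussian shift models $N(\bm g(\theta),\mathrm{Id})$, where $\bm g$ is $C^2$ and $\|\bm g(\theta)-\bm g(\vartheta)\|\ge c\|\theta-\vartheta\|$ near $\Theta$. The $f_j$ are the centered coordinates.
\end{remark}

A model $\cG$ of type (d) with $\bm I_{\cG}=\bm I_{\cP}$ is called a {\bf Gaussian partner} of $\cP$. In (a) one may take $\bm g=2(\sqrt{\pi_1},\dots,\sqrt{\pi_q})$. In (b) one may take a primitive of $\sqrt{I_{\cP}}$, which for a success probability $p$ is $g(p)=2\arcsin\sqrt p$. By Nash's (1956) isometric embedding theorem, a partner exists whenever $\bm I_{\cP}$ is smooth and positive definite near $\Theta$.

Let $\cP=\{P_\theta\}$ and $\cQ=\{Q_\theta\}$ be two models indexed by $\Theta$ which satisfy Assumption \ref{A1}. Put
$$\gamma=1/2\ \text{ if both satisfy Assumption \ref{A2}},\qquad \gamma=1/4\ \text{ otherwise.}$$
We write $\bm I_{\cP}\ge\bm I_{\cQ}$ if $\bm I_{\cP}(\theta)-\bm I_{\cQ}(\theta)$ is non-negative definite for every $\theta\in\Theta$. The first theorem concerns a single stream of responses.

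\begin{theorem}\label{stream}
Suppose $\bm I_{\cP}\ge\bm I_{\cQ}$. For every $m\ge1$ there is a rule, not depending on $\theta$, which turns a sequence $\xi_1,\xi_2,\dots$ into a sequence $\zeta_1,\zeta_2,\dots$ with the following properties.

(i) $\zeta_i$ is computed from $\xi_1,\dots,\xi_{i\vee m}$ and the seed.

(ii) If the $\xi_i$ are i.i.d.\ with law $P_\theta$, then the law $\nu_\theta$ of the infinite sequence $(\zeta_i)$ satisfies
$$\sup_{\theta\in\Theta}h\big(\nu_\theta,Q_\theta^{\otimes\infty}\big)\le Cm^{-\gamma}.$$
\end{theorem}

A {\bf design with burn-in} $m$ assigns the first $dm$ patients to the treatments in rotation. For $n>dm$ it chooses, by any rule based on the responses of patients $1,\dots,n-1$, the assignment $\bm X_n$ and a {\bf report} $Z_n$. The report is whatever is announced at that stage, such as an urn composition, an estimate, the result of a test or a decision to stop. Let $\mathcal L_{\bm\theta}(\cD)$ be the law of the whole sequence $(\bm X_n,Z_n)_{n>dm}$ under the design $\cD$ and the parameter $\bm\theta=(\theta_1,\dots,\theta_d)$. Define
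$$\delta_{d,m}(\cP,\cQ)=\sup_{\cD}\ \inf_{\cD^*}\ \sup_{\bm\theta\in\Theta^d}\big\|\mathcal L_{\bm\theta}(\cD^*)-\mathcal L_{\bm\theta}(\cD)\big\|_{TV},$$
where $\cD$ ranges over the designs for $\cQ$ and $\cD^*$ over those for $\cP$, both with burn-in $m$. Thus, for any loss in $[0,1]$ that depends on the parameter, the assignments and the reports, each risk function attainable under $\cQ$ is attainable under $\cP$ up to this error. The same then holds for Bayes and minimax risks.

\begin{theorem}\label{design}
If $\bm I_{\cP}\ge\bm I_{\cQ}$, then for all $d$ and $m$,
$$\delta_{d,m}(\cP,\cQ)\le C\sqrt d\,m^{-\gamma}.$$
In particular, both $\delta_{d,m}(\cP,\cG)$ and $\delta_{d,m}(\cG,\cP)$ obey this bound when $\cG$ is a Gaussian partner of $\cP$. Conversely, if $\bm I_{\cP}(\vartheta)-\bm I_{\cQ}(\vartheta)$ has a negative eigenvalue at an interior point $\vartheta$ of $\Theta$, then $\liminf_{m\to\infty}\delta_{d,m}(\cP,\cQ)>0$.
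\end{theorem}

The next theorem shows that the dependence on both $d$ and $m$ is exact.

\begin{theorem}\label{sharp}
Let $\cP$ be as in Remark \ref{examples}(b), with $\Theta$ of positive length and a cumulant function which is not quadratic. Let $\cG=\{N(g(\theta),1)\}$ be its Gaussian partner. There is an $m_0$ such that, for all $d\ge1$ and $m\ge m_0$, each of $\delta_{d,m}(\cP,\cG)$ and $\delta_{d,m}(\cG,\cP)$ lies between
$$c\min\big\{1,\sqrt{d/m}\big\}\quad\text{and}\quad C\min\big\{1,\sqrt{d/m}\big\}.$$
\end{theorem}

\begin{remark}\label{pilot}\rm
A design without burn-in can be reproduced with the error of Theorem \ref{design} by first taking $m$ pilot observations on each treatment. After that, each assignment of the original design is given to one real patient. This follows from Theorem \ref{stream} in the same way, since $i\vee m\le i+m$.
\end{remark}

\begin{remark}\rm
We do not know whether $\gamma=1/2$ holds without Assumption \ref{A2}. The theorems compare experiments; they do not assert pathwise rates for $\bm Y_n$ or $\bm N_n$ as in Zhang and Hu (2009).
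\end{remark}

\section{Properties of the local approximations.}

In this section a center $\vartheta\in\Theta$ is fixed and may be used by the rules. The true parameter is $\theta=\vartheta+\bm u$. Our aim is the following proposition, whose constants do not depend on $\vartheta$.

\begin{proposition}\label{local}
Suppose $\bm I_{\cP}\ge\bm I_{\cQ}$. Let $M\ge M_0$, where $M_0$ depends only on the models, and let $r=\lceil\sqrt M\,\rceil$. There is a rule, not depending on $\theta$, which turns $\xi_1,\dots,\xi_{M-r}$ into $\zeta_1,\dots,\zeta_M$. It computes $\zeta_i$ from the $\xi_l$ with $l\le i+r$. If the $\xi_l$ are i.i.d.\ with law $P_\theta$, then
\begin{equation}\label{localbound}
h^2\big(\mathrm{law}(\zeta_1,\dots,\zeta_M),Q_\theta^{\otimes M}\big)\le CM^{-2\gamma}\big(1+M^2\|\bm u\|^4\big).
\end{equation}
\end{proposition}

So the rule looks $r$ responses ahead, but in the end it uses $r$ fewer responses than it produces. The savings will pay for the look-ahead at later stages.

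We shall use the elementary inequality $(\sqrt x-\sqrt y)^2\le2(x-y)^2+I\{y<1/2\}$ for $x,y\ge0$. For two densities $L,L^*$ with respect to a probability $\Pi$ it gives
\begin{equation}\label{elem}
h^2(L\Pi,L^*\Pi)\le2\ep_\Pi(L-L^*)^2+\Pi(L^*<1/2).
\end{equation}

\noindent{\bf Proof of Proposition \ref{local} for $\gamma=1/4$.}
Write $\bm I=\bm I_{\cP}(\vartheta)$. Let $b\ge2$, and let $\bm S$ be the sum of the scores of $b-1$ or $b$ independent responses with law $P_\vartheta$. Bonis (2020) proved that a normalized sum of $b$ i.i.d.\ centered vectors with identity covariance is within $Cb^{-1/2}$ of the standard normal law in the quadratic Wasserstein distance, with $C$ depending on the dimension and the fourth moment. So there is a joint law $\Pi$ of the responses and a vector $\bm G\sim N(\bm 0,b\bm I)$ with $\ep_\Pi\|\bm S-\bm G\|^2\le C$. Consider the densities
$$L=\prod_l\frac{dP_\theta}{dP_\vartheta}(\xi_l),\qquad L^*=\exp\{\bm u\bm G'-b\,\bm u\bm I\bm u'/2\}.$$
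Under $L\Pi$ the responses are i.i.d.\ with law $P_\theta$, and $\bm G$ is drawn given them by a kernel free of $\theta$. Under $L^*\Pi$ we have $\bm G\sim N(b\bm u\bm I,b\bm I)$, and the responses are drawn given $\bm G$ by a kernel free of $\theta$.

Suppose $b\|\bm u\|^2\le c$. Expanding the product into orthogonal terms and using (\ref{smooth}) gives $\ep_\Pi(L-1-\bm u\bm S')^2\le Cb^2\|\bm u\|^4$. The same bound holds for $\ep_\Pi(L^*-1-\bm u\bm G')^2$ and for $\Pi(L^*<1/2)$. By (\ref{elem}),
\begin{equation}\label{block}
h^2(L\Pi,L^*\Pi)\le C(\|\bm u\|^2+b^2\|\bm u\|^4).
\end{equation}
This is trivial if $b\|\bm u\|^2>c$. Hence the responses and the Gaussian vector can be turned into each other with the error (\ref{block}), and the same is true for $\cQ$.

Let $\bm I_*=\bm I_{\cQ}(\vartheta)$. Adding an independent $N(\bm 0,b(\bm I_*-\bm I_*\bm I^{-1}\bm I_*))$ vector to $\bm G\bm I^{-1}\bm I_*$ turns $N(b\bm u\bm I,b\bm I)$ exactly into $N(b\bm u\bm I_*,b\bm I_*)$. So $b-1$ responses from $P_\theta$ yield $b$ responses from $Q_\theta$, again with an error of the form (\ref{block}). Split $\{1,\dots,M\}$ into $r$ consecutive groups with sizes between $2$ and $r$, and apply this to each group. The total squared error is at most $Cr(\|\bm u\|^2+r^2\|\bm u\|^4)$, which gives (\ref{localbound}). $\Box$

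\bigskip
For $\gamma=1/2$ we need three lemmas. The first is a version of the Hellinger process bound (Jacod and Shiryaev, 2003, Chapter V).

\begin{lemma}\label{chain}
Let $\nu,\nu^*$ be mutually absolutely continuous laws of a finite sequence $\omega_1,\dots,\omega_n$. Let $h_i$ be the Hellinger distance between their conditional laws of $\omega_i$ given $\omega_1,\dots,\omega_{i-1}$. Then $h^2(\nu,\nu^*)\le10\,\ep_\nu\sum_ih_i^2$.
\end{lemma}

\noindent{\bf Proof} Let $R_i^2$ be the density of $\nu^*$ with respect to $\nu$ on the first $i$ coordinates, with $R_i\ge0$ and $R_0=1$. Then $\ep_\nu[R_i\,|\,\omega_1,\dots,\omega_{i-1}]=R_{i-1}(1-h_i^2/2)$. Put $\tau=\min\{i:R_i\ge2\}\wedge n$. Since $\ep_\nu R_\tau^2=1$,
$$\ep_\nu(R_\tau-1)^2=2(1-\ep_\nu R_\tau)=\ep_\nu\sum_{i\le\tau}R_{i-1}h_i^2\le2\ep_\nu\sum_ih_i^2 .$$
On $\{\tau<n\}$, the conditional mean of $(R_n-1)^2$ given the past at $\tau$ is at most $R_\tau^2+1\le5(R_\tau-1)^2$. Hence $h^2(\nu,\nu^*)=\ep_\nu(R_n-1)^2\le5\ep_\nu(R_\tau-1)^2$. $\Box$

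\bigskip
We use Skorokhod's embedding in its original form (Kallenberg, 2002, Chapter 14; Hall and Heyde, 1980, Appendix I). To every law $F$ on $\mathbb R$ with mean zero one can attach, measurably in $F$, a random bounded interval containing $0$ with the following property. If $T$ is the time at which an independent standard Brownian motion $W$ first reaches an endpoint, then $W(T)$ has law $F$, $\ep T=\int x^2dF$ and $\ep T^k\le C_k\int x^{2k}dF$.

Take a model satisfying both assumptions. For $j=1,\dots,J$ in turn, use a new Brownian motion $W_j$ to embed the conditional law under $P_\vartheta$ of $f_j$, given that $f_1,\dots,f_{j-1}$ equal the values already embedded. Let $T_j$ be the embedding time. Then draw $\xi$ from $P_\vartheta$ conditioned on $f_j(\xi)=W_j(T_j)$ for all $j\le J$. We call the collection of the intervals, the stopped paths and $\xi$ a {\bf cell}, and denote its law by $\Pi$. Under $\Pi$, the response $\xi$ has law $P_\vartheta$, $\ep T_j=1$, and every moment of $T_j$ is bounded uniformly in $\vartheta$.

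There are two ways to perturb $\Pi$.
\begin{itemize}
\item Let $\Pi_\theta$ have density $L=(dP_\theta/dP_\vartheta)(\xi)$. It is generated from a response with law $P_\theta$ by drawing the rest of the cell from $\Pi(\cdot\,|\,\xi)$.
\item For $\bm w\in\mathbb R^J$, let $\Gamma_{\bm w}$ be the law of the cell when $W_j$ is given the drift $w_j$. The times $T_j$ remain finite, so its density is $e^\Lambda$, where $\Lambda=\sum_j(w_jf_j-w_j^2T_j/2)$.
\end{itemize}
Put $\beta_j=\bm u\bm v_j'$. Since $\sum_j\bm v_j'\bm v_j$ is the Fisher information, $|\beta_j|\le C\|\bm u\|$.

\begin{lemma}\label{cell}
There is $c_1>0$ such that the following holds for $\|\bm u\|\le c_1$. If $w_j=(1+\epsilon_j)\beta_j$ with $|\epsilon_j|\le1/2$, then
$$h^2(\Pi_\theta,\Gamma_{\bm w})\le C\Big(\|\bm u\|^4+\sum_j\epsilon_j^4\Big).$$
Moreover, under $\Pi_\theta$ we have $|\ep T_j-1|\le C\|\bm u\|\le1/2$ and $\ep T_j^4\le C$.
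\end{lemma}

\noindent{\bf Proof} We have $\ep_\Pi\Lambda^8\le C\|\bm u\|^8$ and $\Lambda^+\le C\|\bm u\|\sum_j|f_j|$. For small $c_1$, Assumption \ref{A2} therefore gives $\ep_\Pi e^{4\Lambda^+}\le C$. From $|e^\Lambda-1-\Lambda|\le\Lambda^2e^{\Lambda^+}/2$ and the Cauchy--Schwarz inequality,
$$\ep_\Pi\Big(e^\Lambda-1-\sum_jw_jf_j\Big)^2\le C\|\bm u\|^4 .$$
Also $\Pi(e^\Lambda<1/2)\le C\ep_\Pi\Lambda^4\le C\|\bm u\|^4$. By (\ref{smooth}), $\ep_\Pi(L-1-\sum_j\beta_jf_j)^2\le C\|\bm u\|^4$. The $f_j$ are orthonormal, so (\ref{elem}) bounds $h^2$ by $C(\|\bm u\|^4+\|\bm u\|^2\sum_j\epsilon_j^2)$. This proves the first claim. The second follows from $\ep_\Pi(L-1)^2\le C\|\bm u\|^2$ and the Cauchy--Schwarz inequality. $\Box$

\bigskip
The third lemma controls the stock.

\begin{lemma}\label{stock}
Let $T_1,T_2,\dots$ be i.i.d.\ and non-negative, with $\ep T_1\ge1/2$ and $\ep T_1^4\le C_0$. Let $0\le\eta\le1$ and $\kappa=|\ep T_1-1|+\eta$. Let $e(T)$ stand for either $T-1-\eta$ or $1-T$. There is a constant $A\ge1$, depending only on $C_0$, with the following property. For $b\ge2A$ define
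$$S_0=b,\qquad S_i=S_{i-1}+e(T_i)+\epsilon_iT_i,\qquad\sigma=\min\{i:S_i<2A\},$$
where $\epsilon_i=A/S_{i-1}$ for $i\le\sigma$ and $\epsilon_i=0$ for $i>\sigma$. Then $\epsilon_i\in[0,1/2]$ is a function of $T_1,\dots,T_{i-1}$, and
$$\pr(\sigma\le n)+\ep\sum_{i\le n}\epsilon_i^4\le C(b^{-2}+n\kappa^4),$$
with $C$ depending only on $C_0$.
\end{lemma}

\noindent{\bf Proof} Let $V(x)=(x\vee A)^{-2}$. For $x\ge2A$ and all real $y$,
$$V(x+y)\le x^{-2}-2yx^{-3}+(48y^2+16y^4)x^{-4}.$$
For $y\ge-x/2$ this is Taylor's formula. For $y<-x/2$ it follows from $V\le1\le16y^4x^{-4}$.

Take $y=e(T_1)+AT_1/x$. Then $|y|\le2T_1+2$, so $\ep(48y^2+16y^4)\le C_1$, where $C_1$ depends only on $C_0$. Also $\ep y\ge-\kappa+A/(2x)$. Choose $A=C_1+3$. Since $\kappa x^{-3}\le\kappa^4+x^{-4}$,
$$\ep V(x+y)-V(x)\le2\kappa x^{-3}-3x^{-4}\le2\kappa^4-x^{-4}.$$
Summing up to $\sigma\wedge n$ gives
$$\ep V(S_{\sigma\wedge n})+\ep\sum_{i\le\sigma\wedge n}S_{i-1}^{-4}\le b^{-2}+2n\kappa^4 .$$
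As $V(S_\sigma)\ge(2A)^{-2}$, the lemma follows. $\Box$

\bigskip
\noindent{\bf Proof of Proposition \ref{local} for $\gamma=1/2$.}
The bound is trivial if $\|\bm u\|>c_1$, so we assume $\|\bm u\|\le c_1$. Put
$$b=r/4,\qquad n=M-r,\qquad 1+\eta=(M+2b)/n,\qquad \Delta=M^{-1}+M\|\bm u\|^4 .$$
For large $M_0$ we have $b\ge2A$ and $\eta\le CM^{-1/2}\le1$. By Lemma \ref{cell}, whenever Lemma \ref{stock} is applied below to at most $M$ i.i.d.\ cells with law $\Pi_\theta$, its bound is at most $C\Delta$. The rule has three steps.

\medskip
\emph{Step 1: from $\cP$ to Brownian motion.} Complete the responses $\xi_1,\dots,\xi_n$ to cells of the model $\cP$. These are i.i.d.\ with law $\Pi_\theta$. Let $W_{ij}$ and $T_{ij}$ be the paths and times of the $i$th cell. For each $j$, define $S_{ij}$, $\epsilon_{ij}$ and $\sigma_j$ from $(T_{ij})_i$ as in Lemma \ref{stock}, with $e(T)=T-1-\eta$.

Using new independent standard Brownian motions $\widetilde W_{ij}$, stretch each path to
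$$O_{ij}(t)=W_{ij}\Big(\frac t{1+\epsilon_{ij}}\Big)+\widetilde W_{ij}\Big(\frac{\epsilon_{ij}t}{1+\epsilon_{ij}}\Big),\qquad0\le t\le(1+\epsilon_{ij})T_{ij}.$$
Let $B_j$ be the continuous path obtained by joining $O_{1j},\dots,O_{nj}$. After $i$ responses its length is
$$\sum_{l\le i}(1+\epsilon_{lj})T_{lj}=(1+\eta)i-b+S_{ij}.$$
After $i$ responses the rule releases all the $B_j$ up to time $((1+\eta)i-b)^+$. This is possible as long as $i<\min_j\sigma_j$; from then on the released paths are continued as constants. At $i=n$ the released interval is $[0,M+b]$.

We claim that the released paths are within squared Hellinger distance $C\Delta$ of independent Brownian motions with drifts $\beta_j$. For the proof, let $B_j^\circ$ consist of all $n$ pieces, followed by an independent Brownian motion with drift $\beta_j$. On $[0,M+b]$ it agrees with the released path unless $\min_j\sigma_j\le n$, an event of probability at most $C\Delta$.

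Now change the law of the cells, so that given the earlier ones the $i$th has law $\Gamma_{\bm w_i}$ with $w_{ij}=(1+\epsilon_{ij})\beta_j$. By Lemmas \ref{chain}--\ref{stock}, with the expectation taken under the i.i.d.\ law, this change has squared Hellinger distance at most
\begin{equation}\label{change}
C\,\ep\sum_{i}\Big(\|\bm u\|^4+\sum_j\epsilon_{ij}^4\Big)\le C\Delta .
\end{equation}

Under the new law, order the pieces lexicographically and put the $J$ final continuations last. Given everything before it, $O_{ij}$ is a Brownian motion with unit variance and drift $\beta_j$, stopped at a stopping time. Let $\varphi_1,\dots,\varphi_J$ be bounded deterministic functions with compact support. Then
$$\exp\Big\{\sqrt{-1}\sum_j\int\varphi_j(t)\,d\big(B_j^\circ(t)-\beta_jt\big)+\frac12\sum_j\int\varphi_j^2(t)\,dt\Big\}$$
is a product of finitely many factors, one for each piece. Each factor is a stopped bounded martingale with conditional mean one. So the product has mean one, and the $B_j^\circ$ are independent Brownian motions with drifts $\beta_j$. The claim follows from the triangle inequality.

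\medskip
\emph{Step 2: change of coordinates.} Let $\bm V_{\cP}$ and $\bm V_{\cQ}$ be the matrices whose rows are the vectors $\bm v_j$ of the two models, so that $\bm V_{\cP}'\bm V_{\cP}=\bm I_{\cP}$ and $\bm V_{\cQ}'\bm V_{\cQ}=\bm I_{\cQ}$ at $\vartheta$. Put $\bm K=\bm V_{\cQ}\bm I_{\cP}^{-1}\bm V_{\cP}'$. Then $\bm K\bm V_{\cP}=\bm V_{\cQ}$ and
$$\bm K\bm K'=\bm V_{\cQ}\bm I_{\cP}^{-1}\bm V_{\cQ}'\le\bm V_{\cQ}\bm I_{\cQ}^{-1}\bm V_{\cQ}'\le\mathrm{Id}.$$
Replace $\bm B(t)=(B_j(t))_j$ by $\bm B(t)\bm K'+\widetilde{\bm W}(t)(\mathrm{Id}-\bm K\bm K')^{1/2}$, where $\widetilde{\bm W}$ is a new standard Brownian motion. This turns a Brownian motion with identity covariance and drift $\bm u\bm V_{\cP}'$ exactly into one with identity covariance and drift $\bm u\bm V_{\cQ}'$. It involves no delay.

\medskip
\emph{Step 3: from Brownian motion to $\cQ$.} Now $J$, $\beta_j$, $\Pi_\theta$ and the cells refer to $\cQ$. Suppose first that the input consists of independent Brownian motions $B_j$ on $[0,\infty)$ with drifts $\beta_j$. We generate $M$ cells in turn. For each $j$, define $S_{ij}$, $\epsilon_{ij}$ and $\sigma_j$ as in Lemma \ref{stock}, with $e(T)=1-T$. Let
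$$t_{ij}=\sum_{l\le i}(1-\epsilon_{lj})T_{lj}=b+i-S_{ij}$$
be the length of $B_j$ used by the first $i$ cells. The $j$th embedding of the $i$th cell is driven by
$$W_{ij}(t)=B_j\big(t_{i-1,j}+(1-\epsilon_{ij})t\big)-B_j(t_{i-1,j})+\widetilde W_{ij}(\epsilon_{ij}t),$$
where the $\widetilde W_{ij}$ are again new standard Brownian motions.

By the strong Markov property, after each embedding the unread parts of the $B_j$ are independent Brownian motions with drifts $\beta_j$, independent of everything generated so far. Hence the $i$th cell has conditional law $\Gamma_{\bm w_i}$, with $w_{ij}=(1-\epsilon_{ij})\beta_j$. As in (\ref{change}), the $M$ cells are within squared Hellinger distance $C\Delta$ of i.i.d.\ cells with law $\Pi_\theta$.

Let $\zeta_i$ be the response in the $i$th cell if $i<\min_j\sigma_j$, and a fixed point of the sample space otherwise. The inequality $S_{ij}<2A$ means that $t_{ij}>b+i-2A$. So $\zeta_i$ can be computed from the input on $[0,i+b]$, by abandoning an embedding as soon as it passes that limit. This defines the rule for any continuous input on $[0,M+b]$.

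The sequence $(\zeta_i)$ is a function of the cells. For i.i.d.\ cells it coincides with an i.i.d.\ sample from $Q_\theta$, except on an event of probability at most $C\Delta$. Thus Step 3 has squared error at most $C\Delta$.

\medskip
Composing the three steps gives (\ref{localbound}). The output $\zeta_i$ needs the paths on $[0,i+b]$. These are released after $\lceil(i+2b)/(1+\eta)\rceil\le\min\{i+r,n\}$ responses, as required. $\Box$

\section{Applications.}

We first return to the urn (\ref{urn}). Let the responses be as in Remark \ref{examples}(a). The addition rules are arbitrary, provided that the urn stays non-negative and non-empty. No convergence, balance or eigenvalue condition is imposed. Let $\bm B_1,\dots,\bm B_d$ be independent Brownian motions with identity covariance and drifts $\bm g(\theta_k)=2\sqrt{\bm\pi(\theta_k)}$, the root being taken coordinatewise.

\begin{theorem}\label{urnthm}
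Let $m\ge1$. The following rules exist and do not depend on $\bm\theta$.

(i) A rule which runs the urn on $\bm B_1,\dots,\bm B_d$ and which, up to stage $n$, reads $\bm B_k$ only on $[0,N_{nk}\vee m]$. The law of the resulting process $(\bm Y_n,\bm N_n)_{n\ge1}$ is within $C\sqrt{d/m}$ of the true law in total variation.

(ii) A rule which computes $\widehat{\bm B}_k(t)$, $t=1,2,\dots$, from the first $t\vee m$ responses to treatment $k$. The joint law of all the $\widehat{\bm B}_k(t)$ is within $C\sqrt{d/m}$ of that of the $\bm B_k(t)$ in total variation.
\end{theorem}

\noindent{\bf Proof} The unit increments of $\bm B_k$ are i.i.d.\ observations from the Gaussian partner. Apply Theorem \ref{stream} to each treatment, in one direction for (i) and in the other for (ii), and add the squared Hellinger distances. $\Box$

\bigskip
Part (ii) allows continuous monitoring of any urn trial. Choose a boundary $a(t)$ such that $d$ independent standard Brownian motions of the same dimension all satisfy $\|\bm W_k(t)\|\le a(t)$ at every integer $t\ge m$ with probability $1-\alpha$. Then, with probability at least $1-\alpha-C\sqrt{d/m}$,
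$$\big\|\widehat{\bm B}_k(N_{nk})-N_{nk}\,\bm g(\theta_k)\big\|\le a(N_{nk})\quad\text{for all $n,k$ with }N_{nk}\ge m .$$

Next we consider binary responses with success probabilities $p_k\in[a_0,1-a_0]$, where $0<a_0<1/2$. The Gaussian partner is $N(g(p_k),1)$ with $g(p)=2\arcsin\sqrt p$. The designs below need not have a burn-in. The following theorem limits the power that adaptation can gain. Here $\Phi$ is the standard normal distribution function and $\Phi(z_\alpha)=1-\alpha$.

\begin{theorem}\label{power}
Let $d=2$, $0<\alpha<1$ and $H>0$. Consider any design with $n$ patients and any test of $p_1=p_2$ with level $\alpha$. If $|p_1-p_2|\le Hn^{-1/2}$, the power at $(p_1,p_2)$ is at most
$$\Phi\Big(\sqrt n\,\big|\arcsin\sqrt{p_1}-\arcsin\sqrt{p_2}\,\big|-z_\alpha\Big)+Cn^{-1/2},$$
where $C$ depends only on $a_0$, $\alpha$ and $H$.
\end{theorem}

The main term is the classical power formula for equal allocation.

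\medskip
\noindent{\bf Proof} We may assume that $n$ is large. Let $g(p_0)$ be the midpoint of $g(p_1)$ and $g(p_2)$, and put $D=|g(p_1)-g(p_2)|/2$. Apply Proposition \ref{local} to each treatment, from the Gaussian to the binary model, with center $p_0$ and $M=n$. Take $r$ Gaussian observations on each treatment at the start, and one more at each assignment. This reproduces the trial with $n+2r$ Gaussian observations. The total variation error is at most $\varepsilon=Cn^{-1/2}$, both at $(p_0,p_0)$ and at $(p_1,p_2)$.

Under $(p_0,p_0)$, each Gaussian observation adds to the log-likelihood ratio a term with conditional law $N(-D^2/2,D^2)$, whichever treatment it comes from. So the likelihood ratio has the same law for every design. By the Neyman--Pearson lemma, the power is at most $\Phi(D\sqrt{n+2r}-z_{\alpha+\varepsilon})+\varepsilon$. Since $D\sqrt n\le C$ and $r\le2\sqrt n$, the result follows. $\Box$

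\bigskip
Finally, the {\bf regret} of a design is the expected number of successes lost,
$$\ep\sum_k\big(\max_lp_l-p_k\big)N_{nk}.$$
Let $R_n^{\rm bin}$ and $R_n^{\rm gau}$ be its minimax values over $[a_0,1-a_0]^d$, for binary responses and for the Gaussian partner respectively. For $d\ge2$ the minimax regret is of order $\sqrt n$ (Auer et al., 2002; Audibert and Bubeck, 2009). The two values agree to a smaller order.

\begin{theorem}\label{regret}
For $n\ge2$ we have $|R_n^{\rm bin}-R_n^{\rm gau}|\le Cn^{1/3}\sqrt{\log n}$, where $C$ depends only on $a_0$ and $d$.
\end{theorem}

\noindent{\bf Proof} Let $n$ be large and $m=\lceil n^{2/3}\rceil$. Let $\cD$ be a design for either model whose maximal regret is at most $R+1$, where $R$ is the minimax value of that model. We construct a design for the other model.

Begin with $m$ rounds of successive elimination (Even-Dar, Mannor and Mansour, 2006). In round $t$ each remaining treatment is given once. A treatment is then dropped if its sample mean is more than $2\rho_t$ below the largest remaining one, where $\rho_t=C\sqrt{(\log n)/t}$. For large $C$, with probability at least $1-1/n$ all these sample means are within $\rho_t$ of their expectations. The complementary event contributes at most $1$ to the regret. On the good event a best treatment is never dropped, and each survivor of round $t$ has $\max_lp_l-p_k\le C\rho_t$. So these rounds cost at most $C\sqrt{m\log n}$.

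Now map the $d$ treatments of $\cD$ onto the survivors, with repetitions if necessary, and run $\cD$ as in Remark \ref{pilot} until patient $n$. The pilot observations cost at most $Cm\rho_m$. The loss in the rest of the trial lies in $[0,Cn\rho_m]$, so its expectation is at most $R+1+Cn\rho_mm^{-1/2}$. Each of the three error terms is $O(n^{1/3}\sqrt{\log n})$. $\Box$

\section{Proof of the approximation theorems.}

\noindent{\bf Proof of Theorem \ref{stream}.}
By enlarging $C$ we may assume that $\lfloor m/2\rfloor\ge M_0$. We round the estimators of Assumption \ref{A1} to finite $n^{-1/2}$-nets of $\Theta$. This keeps their accuracy and removes any question of measurability in the center. Put
$$M_1=\lfloor m/2\rfloor,\qquad M_l=M_1+\dots+M_{l-1}=2^{l-2}M_1\quad(l\ge2),\qquad r_l=\lceil\sqrt{M_l}\,\rceil .$$
Divide the output into consecutive blocks of lengths $M_l$, and the input into consecutive blocks of lengths $M_l-r_l$. Turn the $l$th input block into the $l$th output block by Proposition \ref{local}, with independent seeds and with the following centers $\vartheta_l$. The center $\vartheta_1$ is the estimator for $\cP$ computed from the second input block. For $l\ge2$, $\vartheta_l$ is the estimator for $\cQ$ computed from the $M_l$ earlier outputs.

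The first output block uses at most the first $2M_1\le m$ inputs. For $l\ge2$, the output with index $M_l+i$ in the $l$th block uses the earlier output blocks and the inputs up to index
$$M_l-(r_1+\dots+r_{l-1})+i+r_l\le M_l+i .$$
The inequality holds because $x\mapsto\lceil\sqrt x\,\rceil$ is subadditive. This proves (i).

For (ii), let $\nu^{(l)}$ be the law of the output when its first $l$ blocks are replaced by i.i.d.\ variables with law $Q_\theta$, independent of the input, and the later blocks are generated by the rule. Then $\nu^{(0)}=\nu_\theta$. We compare $\nu^{(l-1)}$ with $\nu^{(l)}$.

Condition on the output blocks before the $l$th and on the input blocks after the $l$th. These determine $\vartheta_l$ and are independent of the $l$th input block. Given them and the $l$th output block, the later outputs are generated by the same kernel under both laws. Moreover, $\vartheta_l$ is computed from at least $M_l/2$ i.i.d.\ responses with parameter $\theta$, provided $M_0$ is large. So (\ref{localbound}) gives
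$$h^2(\nu^{(l-1)},\nu^{(l)})\le CM_l^{-2\gamma}\big(1+M_l^2\,\ep\|\theta-\vartheta_l\|^4\big)\le CM_l^{-2\gamma}.$$
On the first $l$ blocks, $\nu^{(l)}$ agrees with $Q_\theta^{\otimes\infty}$. Hence the Hellinger distance between $\nu_\theta$ and $Q_\theta^{\otimes\infty}$ on these blocks is at most $C\sum_kM_k^{-\gamma}\le Cm^{-\gamma}$. As $l\to\infty$ these distances increase to $h(\nu_\theta,Q_\theta^{\otimes\infty})$. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{design}.}
A trial can be generated from $d$ independent i.i.d.\ sequences, where the $i$th patient on treatment $k$ receives the $i$th term of the $k$th sequence as response. The assignments and reports are then a function of these sequences and the seed.

Given a design $\cD$ for $\cQ$, let $\cD^*$ apply Theorem \ref{stream} to each treatment, with independent seeds, and run $\cD$ on the converted responses. After the burn-in, property (i) provides exactly as many converted responses as there are real ones. So $\cD^*$ is a design for $\cP$ with burn-in $m$. The $d$ converted sequences are jointly within squared Hellinger distance $Cdm^{-2\gamma}$ of $\bigotimes_kQ_{\theta_k}^{\otimes\infty}$. This proves the upper bound.

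For the converse, choose $\bm e$ with $\bm e\bm I_{\cP}(\vartheta)\bm e'<\bm e\bm I_{\cQ}(\vartheta)\bm e'$. Let $\theta_1$ be $\vartheta$ or $\vartheta+m^{-1/2}\bm e$ with equal probabilities, and fix the other parameters. Let the first report be a guess of $\theta_1$. Condition (\ref{smooth}) implies local asymptotic normality, so the Bayes error tends to $\Phi(-\frac12\sqrt{\bm e\bm I\bm e'})$, where $\bm I$ is the Fisher information of the model at $\vartheta$. This limit is strictly larger for $\cP$ than for $\cQ$, and the difference bounds $\liminf_m\delta_{d,m}(\cP,\cQ)$ from below. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{sharp}.}
Only the lower bounds remain. Let $\psi$ be the cumulant function, so that $dg/d\theta=\sqrt{\psi''}$. Since $\psi$ is analytic and not quadratic, there is an interior point $t$ with $\psi_3=\psi'''(t)\ne0$. Put $\psi_2=\psi''(t)$ and $\varepsilon=m^{-1/2}$.

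\medskip
\emph{One treatment.} We test $t$ against $t+\varepsilon$ from $m$ responses, with prior odds $e^\lambda$ in favor of $t$. Let $\Lambda$ be the log-likelihood ratio of $t+\varepsilon$ to $t$. The Bayes error is
$$x(\lambda)=\ep_t\min\{e^\Lambda,e^\lambda\}/(1+e^\lambda).$$
We add the subscripts $\cP$ and $\cG$ to distinguish the models.

Let $w$ be a smooth probability density with support in $[1,2]$ or in $[-2,-1]$. Then $\int x(\lambda)w(\lambda)\,d\lambda=\ep_tF(\Lambda)$, where
$$F(y)=\int\frac{\min\{e^y,e^\lambda\}}{1+e^\lambda}\,w(\lambda)\,d\lambda .$$
All derivatives of $F$ are bounded, and $\varphi:=F^{(1)}-F^{(2)}$ equals $w(y)e^y/(1+e^y)$.

Let $\Lambda_0\sim N(-\psi_2/2,\psi_2)$. Under $t$, the variable $\Lambda_{\cP}$ is the constant $-\psi_2/2-\varepsilon\psi_3/6+O(\varepsilon^2)$ plus $\varepsilon$ times a sum of $m$ i.i.d.\ centered variables. These have variance $\psi_2$, third moment $\psi_3$ and all moments finite. The one-term Edgeworth expansion for smooth functions (Barbour, 1986) gives
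$$\ep_tF(\Lambda_{\cP})=\ep F(\Lambda_0)+\frac{\varepsilon\psi_3}6\,\ep\big[(F^{(3)}-F^{(1)})(\Lambda_0)\big]+O(\varepsilon^2).$$
On the other hand, $\Lambda_{\cG}\sim N(-s/2,s)$ with $s=m(g(t+\varepsilon)-g(t))^2=\psi_2+\varepsilon\psi_3/2+O(\varepsilon^2)$. Therefore
$$\ep_tF(\Lambda_{\cG})=\ep F(\Lambda_0)+\frac{\varepsilon\psi_3}4\,\ep\big[(F^{(2)}-F^{(1)})(\Lambda_0)\big]+O(\varepsilon^2).$$
Subtracting, and integrating by parts against the normal density, we obtain
\begin{align*}
\int(x_{\cP}-x_{\cG})\,w\,d\lambda&=-\frac{\varepsilon\psi_3}{12}\,\ep\big[(2\varphi^{(1)}-\varphi)(\Lambda_0)\big]+O(\varepsilon^2)\\
&=-\frac{\varepsilon\psi_3}{6\psi_2}\,\ep[\Lambda_0\varphi(\Lambda_0)]+O(\varepsilon^2).
\end{align*}
The last expectation is positive or negative according to the support of $w$. So for large $m$ there is a $\lambda\in[-2,2]$ with $x_{\cP}(\lambda)-x_{\cG}(\lambda)\ge c\varepsilon$, and another with $x_{\cG}(\lambda)-x_{\cP}(\lambda)\ge c\varepsilon$. Since $\Lambda$ converges in law to $\Lambda_0$ in both models, all these Bayes errors lie in $[c,1/2]$.

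\medskip
\emph{Several treatments.} Fix one of the two directions. Let $x_0$ be the Bayes error in the model to be reproduced and $x_1$ that in the other model, with $\lambda$ chosen so that $x_1\ge x_0+c\varepsilon$. Give $\theta_1,\dots,\theta_d$ independent priors as above. Let $\cD$ report the $d$ Bayes guesses right after the burn-in. The number of wrong guesses then has law $\Bin(d,x_0)$.

Consider any design $\cD^*$ for the other model. Given the burn-in data and the seed, the $\theta_k$ are independent, and each guess is wrong with probability at least its posterior Bayes error. These posterior errors are i.i.d.\ with mean $x_1$. Hence the number of wrong guesses is stochastically at least $\Bin(d,x_1)$. For every $0\le j<d$ it follows that
$$\delta_{d,m}\ge\pr\big(\Bin(d,x_0)\le j\big)-\pr\big(\Bin(d,x_1)\le j\big)=d\int_{x_0}^{x_1}\pr\big(\Bin(d-1,x)=j\big)\,dx .$$

Let $j$ be a mode of $\Bin(d-1,x_0)$. Then $|j-(d-1)x_0|\le1$, and by Chebyshev's inequality the integrand is at least $cd^{-1/2}$ at $x=x_0$. For $x\in[x_0,x_1]$, its logarithm is smaller than at $x_0$ by at most $C\{(x-x_0)+d(x-x_0)^2\}$. So the integrand stays above $cd^{-1/2}$ as long as $x-x_0\le d^{-1/2}$. We conclude that
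$$\delta_{d,m}\ge c\min\{1,\sqrt d\,(x_1-x_0)\}\ge c\min\{1,\sqrt{d/m}\}.\qquad\Box$$

\bigskip
\begin{center}REFERENCES\end{center}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Adusumilli, K. (2025). Risk and optimal policies in bandit experiments. {\em Econometrica} {\bf 93} 1003--1029.
\item Adusumilli, K. (2026). Continuous time asymptotic representations for adaptive experiments. Preprint.
\item Audibert, J.-Y. and Bubeck, S. (2009). Minimax policies for adversarial and stochastic bandits. {\em Proc. 22nd Conference on Learning Theory}.
\item Auer, P., Cesa-Bianchi, N., Freund, Y. and Schapire, R. E. (2002). The nonstochastic multiarmed bandit problem. {\em SIAM J. Comput.} {\bf 32} 48--77.
\item Axelrod, B., Garg, S., Han, Y., Sharan, V. and Valiant, G. (2024). On the statistical complexity of sample amplification. {\em Ann. Statist.} {\bf 52} 2767--2790.
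\item Bai, Z. D. and Hu, F. (2005). Asymptotics in randomized urn models. {\em Ann. Appl. Probab.} {\bf 15} 914--940.
\item Bai, Z. D., Hu, F. and Zhang, L. X. (2002). Gaussian approximation theorems for urn models and their applications. {\em Ann. Appl. Probab.} {\bf 12} 1149--1173.
\item Barbour, A. D. (1986). Asymptotic expansions based on smooth functions in the central limit theorem. {\em Probab. Theory Related Fields} {\bf 72} 289--303.
\item Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. {\em Probab. Theory Related Fields} {\bf 178} 827--860.
\item Cattaneo, M. D., Masini, R. P. and Underwood, W. G. (2022). Yurinskii's coupling for martingales. arXiv:2210.00362.
\item Even-Dar, E., Mannor, S. and Mansour, Y. (2006). Action elimination and stopping conditions for the multi-armed bandit and reinforcement learning problems. {\em J. Mach. Learn. Res.} {\bf 7} 1079--1105.
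\item Fang, X., Koike, Y. and Su, Z.-Y. (2026). Martingale central limit theorems in $p$-Wasserstein distance. arXiv:2609.11557.
\item Grama, I. and Neumann, M. H. (2006). Asymptotic equivalence of nonparametric autoregression and nonparametric regression. {\em Ann. Statist.} {\bf 34} 1701--1732.
\item Greenshtein, E. (1996). Comparison of sequential experiments. {\em Ann. Statist.} {\bf 24} 436--448.
\item Hall, P. and Heyde, C. C. (1980). {\em Martingale Limit Theory and Its Application}. Academic Press, New York.
\item Hirano, K. and Porter, J. R. (2023). Asymptotic representations for sequential decisions, adaptive experiments, and batched bandits. arXiv:2302.03117.
\item Hu, F. and Rosenberger, W. F. (2006). {\em The Theory of Response-Adaptive Randomization in Clinical Trials}. Wiley, New York.
\item Hu, F. and Zhang, L. X. (2004). Asymptotic properties of doubly adaptive biased coin designs for multi-treatment clinical trials. {\em Ann. Statist.} {\bf 32} 268--301.
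\item Jacod, J. and Shiryaev, A. N. (2003). {\em Limit Theorems for Stochastic Processes}, 2nd ed. Springer, Berlin.
\item Janson, S. (2004). Functional limit theorems for multitype branching processes and generalized P\'olya urns. {\em Stochastic Process. Appl.} {\bf 110} 177--245.
\item Kallenberg, O. (2002). {\em Foundations of Modern Probability}, 2nd ed. Springer, New York.
\item Kuang, X. and Wager, S. (2024). Weak signal asymptotics for sequentially randomized experiments. {\em Management Sci.} {\bf 70} 7024--7041.
\item Lamperti, J. (1960). Criteria for the recurrence or transience of stochastic process I. {\em J. Math. Anal. Appl.} {\bf 1} 314--330.
\item Le Cam, L. (1986). {\em Asymptotic Methods in Statistical Decision Theory}. Springer, New York.
\item Mammen, E. (1986). The statistical information contained in additional observations. {\em Ann. Statist.} {\bf 14} 665--678.
\item Nash, J. (1956). The imbedding problem for Riemannian manifolds. {\em Ann. of Math.} {\bf 63} 20--63.
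\item Norberg, E. (2002). Comparison of statistical experiments with filtered probability spaces. {\em Statist. Decisions} {\bf 20} 1--27.
\item Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. {\em Ann. Statist.} {\bf 24} 2399--2430.
\item Thompson, W. R. (1933). On the likelihood that one unknown probability exceeds another in view of the evidence of two samples. {\em Biometrika} {\bf 25} 285--294.
\item Wei, L. J. (1979). The generalized P\'olya's urn design for sequential medical trials. {\em Ann. Statist.} {\bf 7} 291--296.
\item Wei, L. J. and Durham, S. (1978). The randomized play-the-winner rule in medical trials. {\em J. Amer. Statist. Assoc.} {\bf 73} 840--843.
\item Zhang, L. X. (2016). Central limit theorems of a recursive stochastic algorithm with applications to adaptive designs. {\em Ann. Appl. Probab.} {\bf 26} 3630--3658.
\item Zhang, L. X. (2026). Efficient doubly adaptive biased coin designs for multiple treatments. arXiv:2607.17176.
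\item Zhang, L. X. and Hu, F. (2009). The Gaussian approximation for multi-color generalized Friedman's urn model. {\em Sci. China Ser. A} {\bf 52} 1305--1326.
\end{list}}

\end{document}
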